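\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\curv}{H}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[A Harnack inequality for the nonlocal perimeter]{A Harnack inequality for the perimeter of nonlocal minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

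\begin{abstract}
We prove that the perimeter of an \(s\)-minimal surface in a ball is controlled by its perimeter in any smaller ball inside it, with no assumption of minimality, stability, or regularity. In particular, a surface that misses a single ball satisfies a universal surface density estimate from above, and the \(s\)-perimeter of every entire \(s\)-minimal surface in \(\R^d\) grows at most like \(R^{(d-s)/(1-s)}\). This exponent is optimal. On a closed manifold with an arbitrary metric, \(s\)-minimal surfaces of large perimeter become dense at an explicit rate and do not concentrate on null sets. The method does not use the monotonicity formula and applies to a class of anisotropic and non-homogeneous kernels. For these kernels we also prove volumetric density estimates for weak solutions, and show that weak solutions are closed under \(L^1\) convergence, in both cases without an a priori bound on the perimeter.
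\end{abstract}

\maketitle

\section{Introduction}

Much of the theory of minimal surfaces begins with an upper bound on area. With such a bound, sequences of surfaces have limits and entire surfaces have tangent cones at infinity. For minimisers the bound comes from comparison with a competitor, while for general critical points it usually has to be assumed. We refer to \cite{Mag} for the classical theory.

The same division runs through the theory of nonlocal minimal surfaces, which was initiated by Caffarelli, Roquejoffre, and Savin \cite{CRS} and is surveyed in \cite{Serra}. For \(s\in(0,1)\), the \emph{\(s\)-perimeter} of a Borel set \(E\subset\R^d\) in an open set \(\Omega\) is
\begin{equation}\label{eq:per}
 \Per_s(E;\Omega)=\iint_{(E\times E^c)\setminus(\Omega^c\times\Omega^c)}\frac{dx\,dy}{|x-y|^{d+s}},
\end{equation}
where \(E^c=\R^d\setminus E\). The boundaries of its critical points are called \emph{\(s\)-minimal surfaces}. A smooth set is critical exactly when its \emph{\(s\)-mean curvature}
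\[
 \curv_{s,E}(x)=\lim_{\varepsilon\to0^+}\int_{\R^d\setminus B_\varepsilon(x)}\frac{\chi_{E^c}(y)-\chi_E(y)}{|x-y|^{d+s}}\,dy
\]
vanishes on \(\partial E\cap\Omega\), see \cite[Section 6]{FFMMM}. Throughout, \(d\ge2\), sets are identified up to Lebesgue measure zero, and \(\partial E\) is the closed set of points \(x\) such that \(0<|E\cap B_r(x)|<|B_r|\) for every \(r>0\).

\subsection{Density estimates}

Following Kwa\'snicki and Thompson \cite{KT}, we distinguish three estimates at a point \(0\in\partial E\). They are the volumetric density estimate and the surface density estimates from below and from above:
\begin{align}
 \min\{|E\cap B_r|,|B_r\setminus E|\}&\ge cr^d, \tag{V}\label{V}\\
 \Per(E;B_r)&\ge cr^{d-1}, \tag{SB}\label{SB}\\
 \Per(E;B_r)&\le Cr^{d-1}. \tag{SA}\label{SA}
\end{align}
Here \(\Per\) is the classical perimeter. By the relative isoperimetric inequality, \eqref{V} implies \eqref{SB}. Our main concern is \eqref{SA}.

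\subsubsection{Classical minimal surfaces}
Minimisers satisfy all three estimates with dimensional constants \cite[Theorem 16.14]{Mag}. For critical points, \eqref{SA} fails in an uncontrolled way. Any number of parallel hyperplanes can be packed into a thin slab, so the area can be huge in one ball and zero in the next. A locally finite family of parallel hyperplanes can also have arbitrarily fast area growth.

A similar concentration occurs on closed manifolds of dimension between three and seven. For a generic metric, the union of all closed minimal hypersurfaces is dense \cite{IMN}, and some sequence of them equidistributes on average \cite{MNS}. However, an individual hypersurface of large area need not spread out, and there are sequences that concentrate along a given stable hypersurface \cite{SZ}.

\subsubsection{Nonlocal minimal surfaces}
For minimisers of the \(s\)-perimeter, \eqref{V} was proved in \cite{CRS}. Thompson \cite{Tho} obtained \eqref{SB} without minimality. Kwa\'snicki and Thompson \cite{KT} then proved \eqref{V}, for a wide class of kernels, for all viscosity solutions whose boundary has zero Lebesgue measure. Thus the two lower bounds are universal.

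The upper bound \eqref{SA} was proved for stable sets by Cinti, Serra, and Valdinoci \cite{CSV}, and under a bound on the Morse index by Caselli, Florit-Simon, and Serra \cite{CFS}. For general critical points there is a theory that starts from a bound on the \(s\)-perimeter. Under such a bound, Millot, Sire, and Wang \cite{MSW} proved compactness, and Wang, Wei, and Wu \cite{WWW} proved \eqref{SA}. Both works rely on the monotonicity formula, which transfers an upper bound from a ball to the balls it contains. More recently, critical points close to a hyperplane have been treated in \cite{Flat}, and a half-space theorem has been proved in \cite{CT}.

No universal upper bound is possible. As noted in \cite{KT}, the periodic slab
\begin{equation}\label{eq:slab}
 \R^{d-1}\times\bigcup_{k\in\Z}\bigl(2k\delta,(2k+1)\delta\bigr)
\end{equation}
has zero \(s\)-mean curvature, and its \(s\)-perimeter in \(B_1\) is of order \(\delta^{-s}\). In contrast with the classical examples, this one fills all of space as \(\delta\to0\). We show that this is forced: the only way for an \(s\)-minimal surface to have large perimeter is to pass close to every point. In its simplest form, our result is the following.

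\begin{theorem}\label{thm:simple}
Let \(s\in(0,1)\) and let \(\partial E\) be an \(s\)-minimal surface in \(B_2\). If \(\partial E\) does not meet some ball \(B_r(x)\subset B_1\), then
\[
 \Per_s(E;B_1)\le C\,r^{-s(d-s)/(1-s)}\qquad\text{and}\qquad \mathcal H^{d-1}(\partial E\cap B_1)\le C_r .
\]
The constant \(C\) depends only on \(d\) and \(s\), and \(C_r\) depends only on \(d\), \(s\), and \(r\). The power of \(r\) is optimal.
\end{theorem}

\subsection{Main results}

We work with even kernels \(K\in C^1(\R^d\setminus\{0\})\) such that
\begin{equation}\label{K1}
 \lambda|y|^{-d-s}\le K(y),\qquad K(y)+|y||\nabla K(y)|\le\Lambda|y|^{-d-s}
\end{equation}
for some \(s\in(0,1)\) and \(0<\lambda\le\Lambda\). We associate with \(K\) its symbol \(m\) and a matrix \(T\), defined for \(\xi\ne0\) by
\[
 m(\xi)=\int_{\R^d}\bigl(1-\cos(\xi\cdot y)\bigr)K(y)\,dy,\qquad T(\xi)=m(\xi)I-\xi\otimes\nabla m(\xi).
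\]
We assume that \(T\) is elliptic: for some \(N>d\),
\begin{equation}\label{K2}
 \tr T(\xi)\le N\,\omega\cdot T(\xi)\omega\qquad\text{for all }\xi\ne0\text{ and }|\omega|=1 .
\end{equation}
For \(K(y)=|y|^{-d-s}\) we have \(T=m\,(I-s\,\xi\otimes\xi/|\xi|^2)\), so \eqref{K2} holds with
\begin{equation}\label{eq:N}
 N=\frac{d-s}{1-s}.
\end{equation}
Condition \eqref{K2} also holds for \(K(y)=a(y)|y|^{-d-s}\) whenever \(a\) is even, bounded between positive constants, and satisfies \(|y||\nabla a|\le\frac{1-s}{2}a\), see Lemma~\ref{lem:symbol}. We call a constant \emph{universal} if it depends only on \(d\), \(s\), \(\lambda\), \(\Lambda\), and \(N\). The perimeter \(\Per_K\) is defined as in \eqref{eq:per}, with \(K(x-y)\) as the kernel.

\begin{defn}[Stationary sets]
A Borel set \(E\) is \emph{stationary} in an open set \(\Omega\) if, for every open \(\Omega'\Subset\Omega\), we have \(\Per_K(E;\Omega')<\infty\) and
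\[
 \frac{d}{dt}\Big|_{t=0}\Per_K(\phi_t(E);\Omega')=0
\]
whenever \(\phi_t\) is the flow of a vector field \(X\in C^1_c(\Omega';\R^d)\).
\end{defn}

This is the meaning of `\(s\)-minimal' in Theorem~\ref{thm:simple}. It involves no regularity of \(\partial E\) and no quantitative bound on the perimeter. Our main result is a Harnack inequality for the perimeter of such sets.

\begin{theorem}\label{thm:harnack}
Let \(K\) satisfy \eqref{K1}--\eqref{K2}, let \(E\) be stationary in \(B_2\), and set \(P=\Per_K(E;B_1)\). Then
\begin{equation}\label{eq:harnack}
 P\le Cr^{-N}\bigl(\Per_K(E;B_r(x))+r^{d-s}\bigr)\qquad\text{for every ball }B_r(x)\subset B_1,
\end{equation}
and
\begin{equation}\label{eq:weak}
 \bigl|\{x\in B_1:\dist(x,\partial E)>\delta\}\bigr|\le C(\delta^sP)^{-\gamma}\qquad\text{for every }\delta\in(0,1].
\end{equation}
The constants \(C,\gamma>0\) are universal.
\end{theorem}

Inequality \eqref{eq:harnack} goes in the direction opposite to the monotonicity formula. Inequality \eqref{eq:weak} says that most points lie within a distance of order \(P^{-1/s}\) of the surface, which is the spacing in \eqref{eq:slab}.

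Next, we prove \eqref{V} for stationary sets. In \cite{KT} it is necessary to assume that the boundary has zero Lebesgue measure. For stationary sets this becomes a conclusion.

\begin{theorem}\label{thm:volume}
Let \(K\) satisfy \eqref{K1}--\eqref{K2} and let \(E\) be stationary in \(\Omega\). If \(x\in\partial E\) and \(B_r(x)\subset\Omega\), then
\[
 \min\{|E\cap B_r(x)|,|B_r(x)\setminus E|\}\ge\sigma r^d .
\]
Moreover, \(\mathcal H^{d-s}(\partial E\cap\Omega)=0\). The constant \(\sigma>0\) is universal.
\end{theorem}

Together, the two theorems describe all sequences of stationary sets.

\begin{theorem}\label{thm:compact}
Let \(K\) satisfy \eqref{K1}--\eqref{K2}, and let \(E_k\) be stationary in a connected open set \(\Omega\). Along a subsequence, one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The perimeters \(\Per_K(E_k;\cdot)\) are locally bounded in \(\Omega\), the sets \(E_k\) converge in \(L^1_{\rm loc}(\Omega)\) to a set \(E\), and \(\partial E_k\to\partial E\) locally in \(\Omega\) in the Hausdorff sense.
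\item For every ball \(B\Subset\Omega\), we have \(\Per_K(E_k;B)\to\infty\), and \(c\le|E_k\cap B|/|B|\le1-c\) for all large \(k\). The constant \(c>0\) is universal.
\end{enumerate}
Furthermore, if \(E_k\to E\) in \(L^1_{\rm loc}(\R^d)\), then \(E\) is stationary in \(\Omega\) and \(\Per_K(E_k;B)\to\Per_K(E;B)\) for every ball \(B\Subset\Omega\).
\end{theorem}

The last statement is proved in \cite{MSW} for the kernel \(|y|^{-d-s}\) and for sequences with bounded perimeter. For entire surfaces, we obtain a universal growth exponent and a necessary and sufficient condition for \eqref{SA}.

\begin{corollary}\label{cor:entire}
Let \(K\) satisfy \eqref{K1}--\eqref{K2}, and let \(E\) be stationary in \(\R^d\) with \(0\in\partial E\). Then, with universal constants,
\[
 cR^{d-s}\le\Per_K(E;B_R)\le C\Per_K(E;B_1)\,R^N\qquad\text{for all }R\ge1 .
\]
If \(K(y)=|y|^{-d-s}\), then the following are equivalent:
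\begin{enumerate}[label=\textup{(\roman*)}]
\item \(\limsup_{|x|\to\infty}\dist(x,\partial E)/|x|>0\);
\item \(\sup_{x,r}r^{s-d}\Per_s(E;B_r(x))<\infty\);
\item \(\sup_{x,r}r^{1-d}\Per(E;B_r(x))<\infty\).
\end{enumerate}
\end{corollary}

For example, an entire \(s\)-minimal surface that avoids an open cone, however narrow, satisfies \eqref{SA} at all points and scales. The exponent \eqref{eq:N} is larger than the exponent \(d\) of the periodic slab, but it is attained.

\begin{theorem}\label{thm:example}
For every \(d\ge2\) and \(s\in(0,1)\), there is a set \(F\subset\R^d\), bounded by a locally finite family of concentric spheres, such that \(\curv_{s,F}=0\) on \(\partial F\) and
\[
 C^{-1}R^{(d-s)/(1-s)}\le\Per_s(F;B_R)\le CR^{(d-s)/(1-s)}\qquad\text{for all }R\ge1 .
\]
\end{theorem}

Concentric spheres were used in \cite{CN} to construct fractional self-shrinkers, and rotationally symmetric \(s\)-minimal surfaces are studied in \cite{GNT}. The point of Theorem~\ref{thm:example} is the rate of growth.

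Finally, let \((M,g)\) be a closed connected Riemannian manifold of dimension \(d\), with heat kernel \(H_t\). As in \cite{CFS}, up to normalisation, set
\[
 K_s(x,y)=c_{d,s}\int_0^\infty H_t(x,y)\,\frac{dt}{t^{1+s/2}},\qquad \mu_E(A)=\int_{E\cap A}\int_{M\setminus E}K_s,\qquad \Per_s(E)=\mu_E(M).
\]
The constant \(c_{d,s}\) is chosen so that the same formula gives \(|x-y|^{-d-s}\) in \(\R^d\). A set of finite \(s\)-perimeter is stationary if it is critical along the flows of all smooth vector fields.

\begin{theorem}\label{thm:manifold}
Let \(E\subset M\) be stationary with \(P=\Per_s(E)>0\). Then
\begin{equation}\label{eq:manifold}
 \sup_M\dist(\cdot,\partial E)\le CP^{-\frac{1-s}{s(d-s)}}\qquad\text{and}\qquad \vol\{\dist(\cdot,\partial E)>\delta\}\le C(\delta^sP)^{-\gamma}
\end{equation}
for all \(\delta\in(0,1]\), where \(C,\gamma>0\) depend only on \((M,g)\) and \(s\). Moreover, if \(E_k\) are stationary and \(\Per_s(E_k)\to\infty\), then every weak limit of \(\mu_{E_k}/\Per_s(E_k)\) has an almost everywhere positive density in \(L^{d/(d-1)}(M)\).
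\end{theorem}

The min-max construction of \cite{CFS} gives stationary sets \(E_j\) with \(\Per_s(E_j)\) comparable to \(j^{s/d}\). Hence, for \emph{every} metric, the surfaces \(\partial E_j\) converge to \(M\) in the Hausdorff distance. Outside a set of arbitrarily small volume they are dense at the scale \(j^{-1/d}\), like the nodal set of the \(j\)-th eigenfunction of the Laplacian. The concentration found in \cite{SZ} has no nonlocal counterpart.

All of these results come from one observation. Stationarity says that a certain stress tensor is divergence-free, up to terms of lower order. For a classical minimal surface with normal \(\nu\) this tensor is \(I-\nu\otimes\nu\), which is degenerate. For an \(s\)-minimal surface it is an average of the matrices \(I-s\,\nu\otimes\nu\), which are uniformly positive. The perimeter therefore behaves like a nonnegative adjoint solution of a uniformly elliptic equation.

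Several of the tools are borrowed. Doubling and reverse H\"older inequalities for adjoint solutions go back to Bauman \cite{Bau} and to Fabes and Stroock \cite{FS}. Testing a divergence-free positive tensor with a Brenier map is the idea behind Serre's compensated integrability \cite{Serre}. Lemma~\ref{lem:positive} is an elementary form of the sharp G\aa rding inequality. The use of the maximal function in the proof of Theorem~\ref{thm:volume} is taken from \cite{KT}, and the proof of Theorem~\ref{thm:compact} uses the theorem of De Philippis and Rindler \cite{DPR}.

Our class of kernels is smaller than that of \cite{KT}, and we treat solutions rather than subsolutions. We do not know whether \eqref{K2} can be removed.

\subsection{Organisation of paper}
Section~\ref{sec:prelim} introduces the stress tensor and records the known results that we quote. Section~\ref{sec:harnack} contains the proofs of Theorems~\ref{thm:harnack} and~\ref{thm:simple}. Theorems~\ref{thm:volume} and~\ref{thm:compact} and Corollary~\ref{cor:entire} are proved in Section~\ref{sec:volume}. Sections~\ref{sec:example} and~\ref{sec:manifold} deal with Theorems~\ref{thm:example} and~\ref{thm:manifold}.

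\section{Preliminaries on the stress tensor for general kernels}\label{sec:prelim}

From now on, \(K\) satisfies \eqref{K1}--\eqref{K2}, and \(C,c>0\) are universal unless stated otherwise. The assumptions are preserved when \(K\) is replaced by \(\rho^{d+s}K(\rho\,\cdot)\), so all estimates can be rescaled. We write \(A:B=\sum A_{ij}B_{ij}\), \(|A|^2=A:A\), \((DX)_{ij}=\partial_jX_i\), and
\[
 [f]_{s}=\iint_{\R^d\times\R^d}\frac{|f(x)-f(y)|}{|x-y|^{d+s}}\,dx\,dy .
\]

Let \(\Gamma(y)=2K(y)I+\nabla K(y)\otimes y\). This matrix is even in \(y\), and \(|\Gamma|\le CK\). The \emph{energy density} and the \emph{stress tensor} of a set \(E\) are
\[
 e(x)=\chi_E(x)\int_{E^c}K(x-y)\,dy,\qquad S(x)=\chi_E(x)\int_{E^c}\Gamma(x-y)\,dy .
\]
Thus \(|S|\le Ce\). We put \(\mu=e\,dx\). A ball \(B\) of radius \(r\) has \(\Per_K(B;\R^d)\le Cr^{d-s}\), and so
\begin{equation}\label{eq:mu-per}
 \mu(B)\le\Per_K(E;B)\le\mu(B)+Cr^{d-s}.
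\end{equation}
For the same reason,
\begin{equation}\label{eq:hole}
 \Per_K(E;B)\le Cr^{d-s}\qquad\text{if }B\cap\partial E=\varnothing .
\end{equation}

The matrix \(\Gamma\) is not positive in general. Our first lemma shows that its symbol is \(T\), which is positive.

\begin{lemma}\label{lem:symbol}
Under \eqref{K1}, we have \(T(\xi)=\int(1-\cos(\xi\cdot y))\Gamma(y)\,dy\). Condition \eqref{K2} implies \(\tr T\ge m\). It holds with \(N=4(d+1)/(1-s)\) if \(K=a(y)|y|^{-d-s}\) with \(|y||\nabla a|\le\frac{1-s}{2}a\).
\end{lemma}

\begin{proof}
For a matrix \(A\) close to \(I\), a change of variables gives
\begin{equation}\label{eq:change}
 m(A^{\mathsf T}\xi)=\frac1{\det A}\int\bigl(1-\cos(\xi\cdot y)\bigr)K(A^{-1}y)\,dy .
\end{equation}
Hence \(m\) is \(C^1\) away from the origin. Differentiating at \(A=I\), we find
\[
 \xi\otimes\nabla m=-mI-\int\bigl(1-\cos(\xi\cdot y)\bigr)\nabla K\otimes y\,dy,
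\]
which is the first claim.

Summing \eqref{K2} over an orthonormal basis gives \((N-d)\tr T\ge0\). Therefore \(\omega\cdot T\omega\ge0\) for all \(\omega\). Since \(\omega\cdot T\omega=m\) for a unit vector \(\omega\perp\xi\), it follows that \(\tr T\ge m\).

For the last claim, let \(L=\frac{1-s}2\). Taking dilations in \eqref{eq:change} gives \(|\xi\cdot\nabla m-sm|\le Lm\). Taking rotations shows that the component of \(|\xi|\nabla m\) orthogonal to \(\xi\) has length at most \(Lm\). Thus
\[
 (\xi\cdot\omega)(\nabla m\cdot\omega)\le\tfrac12\bigl(|\xi||\nabla m|+\xi\cdot\nabla m\bigr)\le(s+\tfrac32L)m .
\]
So \(\omega\cdot T\omega\ge\frac{1-s}4m\), while \(\tr T\le(d+1)m\).
\end{proof}

By a change of variables, the first variation of \(\Per_K\) along \(X\) is
\[
 \delta_E[X]=\int_E\int_{E^c}J_X(x,y)\,dy\,dx,
\]
where
\[
 J_X(x,y)=\bigl(\dv X(x)+\dv X(y)\bigr)K(x-y)+\nabla K(x-y)\cdot\bigl(X(x)-X(y)\bigr).
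\]
The next lemma says that \(S\) is divergence-free up to an error that does not involve the perimeter.

\begin{lemma}\label{lem:variation}
Let \(E\) be stationary in \(\Omega\) and \(X\in C^2_c(\Omega;\R^d)\). Then
\begin{equation}\label{eq:var1}
 \Bigl|\int S:DX\,dx\Bigr|\le C[DX]_s .
\end{equation}
If, in addition, \(X\) is supported in \(B_{1/2}\), then
\begin{equation}\label{eq:var2}
 \Bigl|\int S:DX\,dx\Bigr|\le C\|X\|_{C^2}\,|E\cap B_1| .
\end{equation}
\end{lemma}

\begin{proof}
Set \(Q_X(x,y)=J_X(x,y)-\Gamma(x-y):DX(x)\). For any set of locally finite perimeter in \(\Omega\), stationary or not,
\begin{equation}\label{eq:split}
 \delta_E[X]=\int S:DX\,dx+\int_E\int_{E^c}Q_X\,dy\,dx .
\end{equation}
By the fundamental theorem of calculus and \eqref{K1},
\[
 |Q_X(x,x+h)|\le\frac{C}{|h|^{d+s}}\Bigl(|DX(x+h)-DX(x)|+\int_0^1|DX(x+th)-DX(x)|\,dt\Bigr).
\]
Hence \(\|Q_X\|_{L^1(\R^{2d})}\le C[DX]_s\), which proves \eqref{eq:var1}.

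Since \(s<1\), the same pointwise bound gives \(\int|Q_X(x,y)|\,dy\le C\|X\|_{C^2}\) for every \(x\). This controls the contribution of \(x\in E\cap B_1\) to \eqref{eq:split}. If \(X\) is supported in \(B_{1/2}\) and \(x\notin B_1\), then \(Q_X(x,y)=\dv_y(K(x-y)X(y))\), whose integral over \(y\in\R^d\) is zero. Therefore
\[
 \Bigl|\int_{E\setminus B_1}\int_{E^c}Q_X\,dy\,dx\Bigr|=\Bigl|\int_{E\setminus B_1}\int_{E\cap B_{1/2}}Q_X\,dy\,dx\Bigr|\le C\|X\|_{C^1}|E\cap B_{1/2}|,
\]
and \eqref{eq:var2} follows.
\end{proof}

We now show that \(S\) is uniformly positive on average, with an error of the same kind.

\begin{lemma}\label{lem:positive}
Let \(B\) be a ball of radius \(\rho\) with \(\mu(B)<\infty\). Let \(Y:\R^d\to\R^d\) be Lipschitz, vanish outside \(B\), and satisfy \(|Y|+\rho|DY|\le b\). Then, with \(\mathcal R=Cb^2\rho^{-s}|E\cap B|\),
\begin{align}
 \int|Y|^2\tr S\,dx&\le N\int Y\cdot SY\,dx+\mathcal R,\label{eq:pos1}\\
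 \int|Y|^2e\,dx&\le\int|Y|^2\tr S\,dx+\mathcal R.\label{eq:pos2}
\end{align}
\end{lemma}

\begin{proof}
Let \(A(y)\) be an even kernel with values in the symmetric matrices and \(|A|\le CK\). Write \(\tilde A(\xi)=\int(1-\cos(\xi\cdot y))A(y)\,dy\) and \(v=\chi_EY\). With the unitary Fourier transform, Plancherel's theorem gives
\[
 \frac12\iint\bigl(v(x)-v(y)\bigr)\cdot A(x-y)\bigl(v(x)-v(y)\bigr)\,dx\,dy=\int\overline{\hat v}\cdot\tilde A\hat v\,d\xi .
\]
Splitting the left-hand side according to whether \(x\) and \(y\) belong to \(E\), we obtain
\begin{equation}\label{eq:plancherel}
\begin{aligned}
 &\int_E\int_{E^c}Y(x)\cdot A(x-y)Y(x)\,dy\,dx\\
 &\qquad=\int\overline{\hat v}\cdot\tilde A\hat v\,d\xi-\frac12\int_E\int_E\bigl(Y(x)-Y(y)\bigr)\cdot A(x-y)\bigl(Y(x)-Y(y)\bigr)\,dy\,dx .
\end{aligned}
\end{equation}
The last integrand vanishes unless \(x\) or \(y\) lies in \(B\). So the last term is bounded in absolute value by
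\[
 Cb^2|E\cap B|\int\min\{1,|h|^2/\rho^2\}K(h)\,dh\le\mathcal R .
\]
Together with \(\mu(B)<\infty\), this also shows that all the integrals converge absolutely.

Now take \(A=N\Gamma^{\rm sym}-(\tr\Gamma)I\), and then \(A=(\tr\Gamma-K)I\). In both cases \(\tilde A\) is positive semidefinite, by \eqref{K2} and Lemma~\ref{lem:symbol}. This gives \eqref{eq:pos1} and \eqref{eq:pos2}.
\end{proof}

Finally, we record the known results that we need for the kernel \(|y|^{-d-s}\). The first bound and the statement on blow-ups follow from the monotonicity formula, see \cite[Section 6]{MSW}. The second bound is the perimeter estimate of \cite{WWW}, applied at scale \(r\). These results are not used in the proofs of Theorems~\ref{thm:harnack}--\ref{thm:compact} or Theorem~\ref{thm:manifold}.

\begin{theorem}[\cite{MSW,WWW}]\label{thm:known}
Let \(E\) be stationary for \(\Per_s\) in \(B_4\), with \(\Per_s(E;B_3)\le A\). Then, for all \(x\in B_1\) and \(r\in(0,1]\),
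\[
 \Per_s(E;B_r(x))\le Cr^{d-s}\qquad\text{and}\qquad\mathcal H^{d-1}(\partial E\cap B_r(x))\le Cr^{d-1},
\]
where \(C\) depends only on \(d\), \(s\), and \(A\). Moreover, for any \(r_k\to0\), a subsequence of \((E-x)/r_k\) converges in \(L^1_{\rm loc}\) to a cone.
\end{theorem}

\section{Proof of Theorem \texorpdfstring{\ref{thm:harnack}}{1.2}}\label{sec:harnack}

The proof rests on two lemmas. Since we will reuse them on manifolds, we allow a small perturbation of stationarity. We say that \(E\) is \emph{\((\kappa,C_0)\)-stationary} if \(\mu(B_{1/2})<\infty\) and
\begin{equation}\label{eq:almost}
 \Bigl|\int S:DX\,dx\Bigr|\le\kappa\int\bigl(|x||DX|+|X|\bigr)\,d\mu+C_0[DX]_s\qquad\text{for all }X\in C^2_c(B_{1/2};\R^d).
\end{equation}
By \eqref{eq:var1}, a set that is stationary in \(B_1\) has this property with \(\kappa=0\). In part (i) of the next two lemmas, the constant \(C\) may also depend on \(C_0\).

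The first lemma is a reverse monotonicity formula.

\begin{lemma}\label{lem:reverse}
There is a universal \(\kappa_0\in(0,\frac1{2N}]\) such that the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(E\) is \((\kappa,C_0)\)-stationary with \(\kappa\le\kappa_0\), then
\[
 \mu(B_{1/4})\le Cr^{-N}\bigl(\mu(B_r)+r^{d-s}\bigr)\qquad\text{for all }r\in(0,\tfrac14].
\]
\item If \(E\) is stationary in \(B_1\) and \(|E\cap B_{1/8}|=0\), then \(\mu(B_{1/4})\le C|E\cap B_1|\).
\end{enumerate}
\end{lemma}

\begin{proof}
For \(0<R\le\frac13\), let
\[
 \psi_R(x)=\Bigl(1-\frac{|x|^2}{R^2}\Bigr)_+^4,\qquad X(x)=\psi_R(x)\,x,\qquad Y(x)=\sqrt8\,\Bigl(1-\frac{|x|^2}{R^2}\Bigr)_+^{3/2}\frac xR .
\]
Then \(DX=\psi_RI-Y\otimes Y\), \([DX]_s=CR^{d-s}\), and \(R\,\partial_R\psi_R=|Y|^2\). Define
\begin{equation}\label{eq:Phi}
 \Phi(R)=\int\psi_R\tr S\,dx .
\end{equation}
This is a \(C^1\) function of \(R\), and
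\begin{equation}\label{eq:Phi2}
 R\Phi'(R)=\int|Y|^2\tr S\,dx,\qquad \int Y\cdot SY\,dx=\Phi(R)-\int S:DX\,dx .
\end{equation}
Applying \eqref{eq:pos2} to \(\sqrt{\psi_R}\,\omega\), where \(\omega\) is a unit vector, and to \(Y\), we get
\begin{equation}\label{eq:Phi3}
 \int\psi_R\,d\mu\le\Phi(R)+CR^{-s}|E\cap B_R|,\qquad\int|Y|^2\,d\mu\le R\Phi'(R)+CR^{-s}|E\cap B_R| .
\end{equation}

(i) We have \(|x||DX|+|X|\le CR(\psi_R+|Y|^2)\). Hence \eqref{eq:pos1}, \eqref{eq:Phi2}, \eqref{eq:almost}, and \eqref{eq:Phi3} give
\[
 R\Phi'\le N\Phi+C_1\kappa R\,(\Phi+R\Phi')+CR^{d-s},
\]
with \(C_1\) universal. Choose \(\kappa_0\) so that \(C_1\kappa_0\le1\). Then
\[
 R\Phi'\le n(R)\Phi+CR^{d-s},\qquad\text{where } n(R)=\frac{N+C_1\kappa R}{1-C_1\kappa R}\le N+CR .
\]
The integrating factor satisfies \(\exp\int_t^{1/3}n(R)R^{-1}dR\le Ct^{-N}\). Since \(\Phi(r)\le C\mu(B_r)\) and \(N>d-s\), we conclude that
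\[
 \Phi(\tfrac13)\le Cr^{-N}\mu(B_r)+C\int_r^{1/3}t^{d-s-N-1}\,dt\le Cr^{-N}\bigl(\mu(B_r)+r^{d-s}\bigr).
\]
The claim follows from \eqref{eq:Phi3}, because \(\psi_{1/3}\ge c\) on \(B_{1/4}\).

(ii) We use \eqref{eq:var2} in place of \eqref{eq:almost}. This gives \(R\Phi'\le N\Phi+C|E\cap B_1|\) for \(R\in[\frac18,\frac13]\). Since \(S\) vanishes outside \(E\), we have \(\Phi(\frac18)=0\). Thus \(\Phi(\frac13)\le C|E\cap B_1|\), and \eqref{eq:Phi3} completes the proof.
\end{proof}

The second lemma shows that the perimeter cannot concentrate on a small set. In the rest of the paper we write
\[
 p=\frac d{d-1},\qquad g_\delta(z)=\delta^{-d}\mu(B_\delta(z)).
\]

\begin{lemma}\label{lem:Lp}
Let \(0<\delta\le\frac1{20}\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(E\) is \((\kappa,C_0)\)-stationary with \(\kappa\le\kappa_0\), then \(\|g_\delta\|_{L^p(B_{1/4})}\le C(\mu(B_{1/2})+\delta^{-s})\).
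\item If \(E\) is stationary in \(B_1\), then \(\|g_\delta\|_{L^p(B_{1/4})}\le C\mu(B_{1/2})+C_\delta|E\cap B_1|\), where \(C_\delta\) may also depend on \(\delta\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\mathcal E=C\delta^{-s}\) in case (i) and \(\mathcal E=C_\delta|E\cap B_1|\) in case (ii), with constants that may change from line to line. Fix a radial function \(\eta\in C_c^\infty(B_2)\) that is positive on \(\overline{B_1}\) and has \(\int\eta^2=1\). Set
\[
 \eta_\delta=\delta^{-d/2}\eta(\cdot/\delta),\qquad e_\delta=e*\eta_\delta^2,\qquad S_\delta=S*\eta_\delta^2 .
\]
Then \(g_\delta\le Ce_\delta\). Lemma~\ref{lem:positive} with \(Y=\eta_\delta(\cdot-z)\omega\) gives
\begin{equation}\label{eq:Sdelta}
 \omega\cdot S_\delta(z)\omega\ge N^{-1}e_\delta(z)-\mathcal E\qquad\text{for }z\in B_{3/8},\ |\omega|=1 .
\end{equation}

Fix \(\zeta\in C_c^\infty(B_{3/8})\) with \(0\le\zeta\le1\) and \(\zeta=1\) on \(B_{1/4}\). Let \(\varphi\) be any smooth convex function with \(|\nabla\varphi|\le1\), and set
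\[
 X=(\zeta\nabla\varphi)*\eta_\delta^2\in C_c^\infty(B_{1/2};\R^d).
\]
By convexity \(|D^2\varphi|\le\Delta\varphi\), and integration by parts gives \(\int\zeta\Delta\varphi\le C\). Hence \(\|D(\zeta\nabla\varphi)\|_{L^1}\le C\), which implies \([DX]_s\le C\delta^{-s}\). Also \(\|X\|_{C^2}\le C_\delta\).

Diagonalising \(D^2\varphi\) and using \eqref{eq:Sdelta}, we obtain
\[
 \int S:DX=\int\zeta\,S_\delta:D^2\varphi+\int S_\delta:(\nabla\varphi\otimes\nabla\zeta)\ge\frac1N\int\zeta e_\delta\Delta\varphi-C\mu(B_{1/2})-\mathcal E .
\]
On the other hand, \eqref{eq:almost} in case (i), or \eqref{eq:var2} in case (ii), gives
\[
 \int S:DX\le\frac1{2N}\int\zeta e_\delta\Delta\varphi+C\mu(B_{1/2})+\mathcal E .
\]
Therefore
\begin{equation}\label{eq:ABP}
 \int\zeta e_\delta\,\Delta\varphi\,dx\le C\mu(B_{1/2})+\mathcal E .
\end{equation}

Now let \(f\in C_c^\infty(B_{1/4})\) be nonnegative with \(\int f^d=1\). By the theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{Vil}, there is a convex function \(\varphi\) on \(\R^d\), with \(|\nabla\varphi|\le1\), whose gradient transports \(f^d\,dx\) to the normalised Lebesgue measure on \(B_1\), and which satisfies \(\det D^2\varphi=|B_1|f^d\) almost everywhere on \(\{f>0\}\). The inequality of arithmetic and geometric means gives \(\Delta\varphi\ge cf\) in the sense of distributions. Applying \eqref{eq:ABP} to mollifications of \(\varphi\), we get \(\int fe_\delta\le C\mu(B_{1/2})+\mathcal E\). The lemma follows by duality.
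\end{proof}

We can now prove the Harnack inequality.

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
After rescaling, Lemma~\ref{lem:reverse}(i) states that
\begin{equation}\label{eq:doubling}
 \mu(B_R(z))\le C(R/r)^N\bigl(\mu(B_r(z))+r^{d-s}\bigr)\qquad\text{for }0<r\le R,
\end{equation}
whenever \(E\) is stationary in \(B_{4R}(z)\). For \(z\in\overline{B_1}\), let \(f(z)=1+\mu(B_{1/4}(z))\). Taking \(R=\frac14\) and \(r=\frac18\) shows that \(f(z)\le Cf(z')\) when \(|z-z'|\le\frac18\). By a chain of balls, \(\sup f\le C\inf f\). Using \eqref{eq:doubling} once more, for any \(B_r(x)\subset B_1\),
\begin{equation}\label{eq:chain}
 \sup_{z\in\overline{B_1}}\mu(B_{1/4}(z))\le Cf(x)\le Cr^{-N}\bigl(\mu(B_r(x))+r^{d-s}\bigr).
\end{equation}
Covering \(B_1\) and using \eqref{eq:mu-per}, we obtain \eqref{eq:harnack}.

We turn to \eqref{eq:weak}. We may assume that \(P\) exceeds a large universal constant, since otherwise the estimate is trivial. By the above and \eqref{eq:hole}, the set in \eqref{eq:weak} is then empty for \(\delta\ge\frac1{100}\). So let \(\delta<\frac1{100}\), and put \(w=g_\delta+\delta^{-s}\). We claim that
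\begin{equation}\label{eq:RH}
 \Bigl(R^{-d}\int_{B_{2R}(x)}w^p\Bigr)^{1/p}\le CR^{-d}\int_{B_R(x)}w\qquad\text{for }x\in B_{3/2},\ 0<R\le\tfrac1{100}.
\end{equation}

Suppose first that \(R\ge\delta\). By Lemma~\ref{lem:Lp}(i), rescaled to \(B_{20R}(x)\), and by \eqref{eq:doubling}, the left-hand side is at most
\[
 C\bigl(R^{-d}\mu(B_{10R}(x))+\delta^{-s}\bigr)\le C\bigl(R^{-d}\mu(B_R(x))+\delta^{-s}\bigr).
\]
Fubini's theorem gives \(\mu(B_R(x))\le C\int_{B_R(x)}g_\delta\), and \eqref{eq:RH} follows. If \(R<\delta\) and \(z,z'\in B_{2R}(x)\), then \(B_\delta(z)\subset B_{5\delta}(z')\). So \eqref{eq:doubling} gives \(w(z)\le Cw(z')\), and \eqref{eq:RH} holds in this case too.

By \eqref{eq:RH}, the weight \(w\) is locally doubling and satisfies a reverse H\"older inequality. It is therefore locally an \(A_\infty\) weight, with universal constants \cite{CF}. That is, there are universal \(\gamma,r_1>0\) such that
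\[
 \frac{|A|}{|B|}\le C\Bigl(\frac{\int_Aw}{\int_Bw}\Bigr)^\gamma
\]
for every ball \(B\) of radius \(r_1\) centred in \(B_1\) and every measurable \(A\subset B\).

Take \(A=\{z\in B:\dist(z,\partial E)>\delta\}\). By \eqref{eq:hole}, we have \(w\le C\delta^{-s}\) on \(A\). By \eqref{eq:doubling} and the bound \(\sup f\le C\inf f\), we have \(\int_Bw\ge c(\mu(B)+1)\ge cP\). Hence \(|A|\le C(\delta^sP)^{-\gamma}\), and covering \(B_1\) by such balls proves \eqref{eq:weak}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
With \(N\) as in \eqref{eq:N}, we have \(N-(d-s)=s(d-s)/(1-s)\). So the first estimate follows from \eqref{eq:harnack} and \eqref{eq:hole}. For the second, \eqref{eq:chain} bounds the \(s\)-perimeter in each ball \(B_{1/4}(z)\) with \(z\in\overline{B_1}\). We apply Theorem~\ref{thm:known} in these balls and cover \(B_1\).

For optimality, let \(F\) be the set of Theorem~\ref{thm:example}. For large \(R\), the boundary of \(F/R\) misses a ball of radius \(c/R\) in \(B_1\), and \(\Per_s(F/R;B_1)\ge cR^{N-(d-s)}\).
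\end{proof}

\section{Proof of Theorems \texorpdfstring{\ref{thm:volume} and \ref{thm:compact}}{1.3 and 1.4}}\label{sec:volume}

We begin with a clearing-out lemma. For the kernel \(|y|^{-d-s}\), statements of this type follow from the monotonicity formula \cite{MSW}. Here we use Lemma~\ref{lem:Lp} and a stopping time argument instead. Set
\[
 \Theta(x,r)=r^{s-d}\mu(B_r(x))+r^{-d}|E\cap B_r(x)| .
\]

\begin{lemma}\label{lem:clearing}
There is a universal \(\theta_0>0\) such that, if \(E\) is stationary in \(B_r(x)\) and \(\Theta(x,r)\le\theta_0\), then \(|E\cap B_{r/2}(x)|=0\).
\end{lemma}

\begin{proof}
Let \(W(x,r)=r^{d-s}\Theta(x,r)^p\).

\emph{Step 1.} We claim that there are universal \(\varepsilon\in(0,\frac1{40})\) and \(\theta\in(0,|B_1|)\) with the following property. If \(E\) is stationary in \(B_r(x)\) and \(\Theta(x,r)\le\theta\), then there are finitely many points \(z_i\in B_{r/8}(x)\) such that
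\begin{equation}\label{eq:step}
 B_{r/8}(x)\subset\bigcup_iB_{\varepsilon r/8}(z_i)\qquad\text{and}\qquad\sum_iW(z_i,\varepsilon r)\le\tfrac12W(x,r).
\end{equation}

By scaling, take \(x=0\) and \(r=1\), and write \(\Theta=\Theta(0,1)\). The embedding of \(W^{s,1}(B_1)\) into \(L^{d/(d-s)}(B_1)\), applied to \(\chi_E\), gives
\begin{equation}\label{eq:sobolev}
 |E\cap B_1|\le C\Theta^{d/(d-s)}\le C\theta^{s/(d-s)}\Theta .
\end{equation}
Let \(\{z_i\}\) be a maximal \(\frac\varepsilon8\)-separated subset of \(B_{1/8}\). The balls \(B_{\varepsilon/16}(z_i)\) are disjoint and contained in \(B_{1/4}\). On the \(i\)-th ball, \(g_{2\varepsilon}\ge(2\varepsilon)^{-d}\mu(B_\varepsilon(z_i))\). Therefore
\[
 \sum_i\varepsilon^{d-s}\bigl(\varepsilon^{s-d}\mu(B_\varepsilon(z_i))\bigr)^p\le C\varepsilon^{s(p-1)}\|g_{2\varepsilon}\|^p_{L^p(B_{1/4})}.
\]
The volume terms in \(\sum_iW(z_i,\varepsilon)\) contribute at most \(C_\varepsilon|E\cap B_1|^p\). By Lemma~\ref{lem:Lp}(ii) and \eqref{eq:sobolev},
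\[
 \sum_iW(z_i,\varepsilon)\le\bigl(C\varepsilon^{s(p-1)}+C_\varepsilon\theta^{ps/(d-s)}\bigr)\Theta^p .
\]
Choosing first \(\varepsilon\) and then \(\theta\) small proves the claim.

\emph{Step 2.} Under the same hypotheses, we show that
\begin{equation}\label{eq:superlinear}
 \Theta(x,r/8)\le C_2\,\Theta(x,r)^p .
\end{equation}
Again take \(x=0\) and \(r=1\). Starting from \(B_1\), we construct generations of balls. A ball \(B_\rho(z)\) is \emph{stopped} if \(\Theta(z,\rho)>\theta\). Otherwise, its children are the balls \(B_{\varepsilon\rho}(z_i)\subset B_\rho(z)\) given by Step 1. The sum of \(W\) over the \(k\)-th generation is at most \(2^{-k}W(0,1)\). So the sum of \(W\) over all stopped balls is at most \(W(0,1)\).

Let \(y\in B_{1/8}\) be a point of density one of \(E\). If \(y\) belonged to no stopped ball, then by \eqref{eq:step} it would belong to a ball \(B_\rho(z)\) with \(\Theta(z,\rho)\le\theta\) in every generation. This is impossible, because \(\rho^{-d}|E\cap B_\rho(z)|\to|B_1|>\theta\) along such a sequence. Hence the stopped balls cover almost all of \(E\cap B_{1/8}\). The measure \(\mu\) is absolutely continuous and is carried by \(E\), so
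\[
 \mu(B_{1/8})+|E\cap B_{1/8}|\le\sum_{\rm stopped}\rho^{d-s}\Theta(z,\rho)\le\theta^{1-p}\sum_{\rm stopped}W(z,\rho)\le\theta^{1-p}\,\Theta(0,1)^p .
\]
This proves \eqref{eq:superlinear}.

\emph{Step 3.} Let \(\theta_0=2^{-d}\min\{\theta,(2C_2)^{-1/(p-1)}\}\). If \(\Theta(x,r)\le\theta_0\) and \(y\in B_{r/2}(x)\), then \(\Theta(y,r/2)\le2^d\theta_0\). Iterating \eqref{eq:superlinear} gives \(\Theta(y,8^{-k}r/2)\to0\). So \(E\) has no point of density one in \(B_{r/2}(x)\), and the lemma follows.
\end{proof}

To pass from small perimeter to small volume, we follow \cite{KT} and look at a point where \(E\) is sparse at every scale.

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
The complement of a stationary set is stationary. By scaling, it is therefore enough to show that \(0\notin\partial E\) whenever \(E\) is stationary in \(B_1\) and \(|E\cap B_1|\le\sigma\), with \(\sigma\) small.

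By the Hardy--Littlewood maximal inequality, there is a Lebesgue point \(x\in B_{1/32}\) of \(e\) such that
\[
 |E\cap B_r(x)|\le C\sigma r^d\qquad\text{for all }r\in(0,\tfrac12].
\]
At such a point \(r^{s-d}\mu(B_r(x))\to0\). Hence, if \(\sigma\) is small, \(\Theta(x,r)<\theta_0\) for all small \(r\).

Suppose that \(\Theta(x,r)=\theta_0\) for some \(r\le\frac18\). Lemma~\ref{lem:clearing} gives \(|E\cap B_{r/2}(x)|=0\). Then Lemma~\ref{lem:reverse}(ii), rescaled to \(B_{4r}(x)\), gives
\[
 \theta_0=\Theta(x,r)\le Cr^{-d}|E\cap B_{4r}(x)|\le C\sigma,
\]
which is false for small \(\sigma\). Since \(\Theta(x,\cdot)\) is continuous, we conclude that \(\Theta(x,\frac18)<\theta_0\). By Lemma~\ref{lem:clearing} again, \(|E\cap B_{1/16}(x)|=0\), and so \(0\notin\partial E\).

For the last statement, the estimate just proved and \eqref{K1} give
\begin{equation}\label{eq:lower}
 \mu(B_r(x))\ge\lambda(2r)^{-d-s}|E\cap B_r(x)|\,|B_r(x)\setminus E|\ge cr^{d-s}
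\end{equation}
whenever \(x\in\partial E\) and \(B_r(x)\subset\Omega\). Since \(e\in L^1_{\rm loc}(\Omega)\), the set of points where \(\limsup_{r\to0}r^{s-d}\mu(B_r(x))>0\) has zero \(\mathcal H^{d-s}\) measure, see \cite[Section 2.4.3]{EG}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
We write \(e_k\), \(S_k\), and \(\mu_k\) for the quantities associated with \(E_k\).

\emph{Step 1: the alternative.} By \eqref{eq:doubling} and the connectedness of \(\Omega\), for any two balls \(B,B'\Subset\Omega\) we have \(\mu_k(B)\le C_{B,B'}(\mu_k(B')+1)\). So, along a subsequence, \(\mu_k(B)\) either is bounded for every \(B\) or tends to infinity for every \(B\).

In the second case, \eqref{eq:hole} shows that \(\partial E_k\) eventually meets every ball. Theorem~\ref{thm:volume} then gives (b).

In the first case, the compact embedding of \(W^{s,1}\) into \(L^1\) gives a limit \(E\). By Theorem~\ref{thm:volume}, every accumulation point in \(\Omega\) of points \(x_k\in\partial E_k\) belongs to \(\partial E\), and \(E\) satisfies \eqref{V} there for small radii. Conversely, a ball in \(\Omega\) that meets \(\partial E\) meets \(\partial E_k\) for all large \(k\). This proves (a). By the Lebesgue density theorem, it also shows that \(|\partial E\cap\Omega|=0\).

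\emph{Step 2: the defect measures.} Assume now that \(E_k\to E\) in \(L^1_{\rm loc}(\R^d)\). No subsequence can satisfy (b), since that would contradict the Lebesgue density theorem for \(E\). So (a) holds, and \(E\) has locally finite perimeter in \(\Omega\) by Fatou's lemma. Given any subsequence, we pass to a further one along which \(\chi_{E_k}\to\chi_E\) almost everywhere and
\[
 e_k\,dx\rightharpoonup e\,dx+\nu,\qquad S_k\,dx\rightharpoonup S\,dx+\tau
\]
as Radon measures in \(\Omega\).

Fatou's lemma, applied with the nonnegative kernels \(K\) and \(CK\pm\Gamma_{ij}\), shows that \(\nu\ge0\) and \(|\tau|\le C\nu\). On compact subsets of \(\Omega\setminus\partial E\), the functions \(e_k\) and \(S_k\) are eventually bounded and converge almost everywhere. Hence \(\nu\) and \(\tau\) are carried by the null set \(\partial E\cap\Omega\).

Apply \eqref{eq:plancherel} to \(E_k\), with \(A=N\Gamma^{\rm sym}-KI\) and \(Y=\eta\omega\), where \(\eta\) is smooth and supported in a ball \(B\Subset\Omega\) and \(|\omega|=1\). Here \(\tilde A\ge0\), so the Fourier term is lower semicontinuous as \(k\to\infty\). The last term converges by dominated convergence. Subtracting the same identity for \(E\), we get
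\begin{equation}\label{eq:defect}
 N\,\omega\cdot\tau\omega\ge\nu\qquad\text{for all }|\omega|=1 .
\end{equation}
Finally, \(Q_X\in L^1(\R^{2d})\), so we can pass to the limit in \eqref{eq:split}. This gives
\begin{equation}\label{eq:limit}
 \delta_E[X]+\int DX:d\tau=0\qquad\text{for all }X\in C_c^\infty(\Omega;\R^d).
\end{equation}

\emph{Step 3: the defect measures vanish.} Fix balls \(B'\Subset B\Subset\Omega\). We claim that there are integrable functions \(G\) and \(b\), matrix-valued and vector-valued respectively, such that
\[
 \delta_E[X]=\int_{B'}(G:DX+b\cdot X)\,dx\qquad\text{for all }X\in C_c^\infty(B';\R^d).
\]
Indeed, for \(x,y\in B\), the integrand \(J_X\) is a linear combination of \(DX(x)\), \(DX(y)\), and \(\int_0^1DX(x+t(y-x))\,dt\). Its coefficients are bounded by \(CK(x-y)\), so they are integrable on \((E\cap B)\times(B\setminus E)\). Each map \((x,y)\mapsto x+t(y-x)\) sends absolutely continuous measures to absolutely continuous measures. The pairs with one point outside \(B\) contribute bounded coefficients of \(\dv X\) and \(X\). This proves the claim.

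By \eqref{eq:limit}, we have \(\dv(G\,dx+\tau)=b\,dx\) in \(B'\). We now use \cite[Theorem 1.1]{DPR} in the following form: if the divergence of a \(d\times d\) matrix-valued measure is a measure, then its polar is a non-invertible matrix almost everywhere with respect to its singular part. The singular part here is \(\tau\). But \(d\tau/d\nu\) is invertible \(\nu\)-almost everywhere, by \eqref{eq:defect}. Hence \(\nu=0\) and \(\tau=0\).

It follows from \eqref{eq:limit} that \(E\) is stationary. Moreover \(\mu_k\rightharpoonup\mu\) along the whole sequence, so \(\mu_k(B)\to\mu(B)\) for every ball \(B\Subset\Omega\). The difference \(\Per_K(E_k;B)-\mu_k(B)\) converges by dominated convergence, which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entire}]
The lower bound is \eqref{eq:lower}. The upper bound follows from \eqref{eq:doubling} and \eqref{eq:mu-per}, since \(\mu(B_1)\ge c\).

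Let \(K(y)=|y|^{-d-s}\). If (i) holds, there are \(\vartheta>0\) and \(R_k\to\infty\) such that \(B_{R_k}\) contains a ball of radius \(\vartheta R_k\) that misses \(\partial E\). By Theorem~\ref{thm:simple}, \(\Per_s(E;B_{R_k})\le C_\vartheta R_k^{d-s}\). Applying Theorem~\ref{thm:known} to \(3E/R_k\) and letting \(k\to\infty\) gives (ii) and (iii).

If (i) fails, fix \(\varepsilon\in(0,1)\). For large \(R\), every point of \(B_R\) is within distance \(\varepsilon R\) of \(\partial E\). So \(B_{3R}\) contains at least \(c\varepsilon^{-d}\) disjoint balls of radius \(\varepsilon R\) centred on \(\partial E\). By \eqref{eq:lower}, Theorem~\ref{thm:volume}, and the relative isoperimetric inequality,
\[
 \Per_s(E;B_{3R})\ge c\varepsilon^{-s}R^{d-s}\qquad\text{and}\qquad\Per(E;B_{3R})\ge c\varepsilon^{-1}R^{d-1}.
\]
Since \(\varepsilon\) is arbitrary, both (ii) and (iii) fail.
\end{proof}

\section{Proof of Theorem \texorpdfstring{\ref{thm:example}}{1.6}}\label{sec:example}

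In this section \(K(y)=|y|^{-d-s}\), the exponent \(N\) is given by \eqref{eq:N}, and \(\Per_s(E)=\Per_s(E;\R^d)\). We first construct radial solutions in a ball by \emph{maximising} the perimeter.

\begin{lemma}\label{lem:radial}
There are sets \(E_n\subset B_1\), each bounded by finitely many spheres centred at the origin, that are stationary in \(B_1\) and satisfy \(\Per_s(E_n;B_{1/3})\to\infty\).
\end{lemma}

\begin{proof}
We use two elementary facts. Let \(E\) have finite \(s\)-perimeter, and let \(D=B_{\rho+t}\setminus B_\rho\subset B_1\), where \(\rho\ge0\). First,
\begin{equation}\label{eq:remove}
 |\Per_s(E\triangle D)-\Per_s(E)|\le\Per_s(D)\le Ct^{1-s}.
\end{equation}
Second, if \(\dist(D,\partial E)\ge\ell>0\), then
\begin{equation}\label{eq:insert}
 \Per_s(E\triangle D)-\Per_s(E)\ge\Per_s(D)-C\ell^{-s}|D|\ge(ct^{-s}-C\ell^{-s})|D| .
\end{equation}
The right-hand side is positive when \(t\) is small.

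For \(n\ge2\), consider the sets \(B_{r_1}\triangle\cdots\triangle B_{r_n}\triangle B_1\) with \(0\le r_1\le\dots\le r_n\le1\). By \eqref{eq:remove}, their perimeter is a continuous function of the radii. Let \(E_n\) be a maximiser.

We claim that its radii satisfy \(0<r_1<\dots<r_n<1\). If two radii coincide, they cancel, and we can use them to insert a thin shell away from \(\partial E_n\). If the radii are distinct and \(r_1=0\), we can insert a small ball at the origin. If they are distinct and \(r_n=1\), we can insert a thin shell \(B_1\setminus B_{1-t}\). In each case \eqref{eq:insert} contradicts maximality.

Hence the derivative of the perimeter with respect to each \(r_i\) vanishes. Up to sign, this derivative is the integral of \(\curv_{s,E_n}\) over \(\partial B_{r_i}\), where the curvature is constant by symmetry. So \(\curv_{s,E_n}=0\) on \(\partial E_n\cap B_1\), and \(E_n\) is stationary in \(B_1\).

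Now fix a small \(\ell>0\), and suppose that some interval of length \(3\ell\) in \((\frac18,\frac14)\) contains none of the \(r_i\). By \eqref{eq:insert}, inserting a suitable shell there increases the perimeter by a positive amount independent of \(n\). By \eqref{eq:remove}, deleting the two closest of the original radii then decreases it by at most \(Cn^{s-1}\). The resulting set is admissible, which contradicts maximality when \(n\) is large.

Thus, for large \(n\), the ball \(B_{1/3}\) contains at least \(c\ell^{-d}\) disjoint balls of radius \(\ell\) centred on \(\partial E_n\). By \eqref{eq:lower}, \(\Per_s(E_n;B_{1/3})\ge c\ell^{-s}\). Since \(\ell\) is arbitrary, the lemma follows.
\end{proof}

The theorem follows because, for radial sets, the reverse monotonicity formula is an equality up to its error term.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
For the present kernel \(\tr S=(d-s)e\), so the function in \eqref{eq:Phi} is \(\Phi(R)=(d-s)\int\psi_R\,d\mu\). Let \(E\) be radial and stationary in \(B_1\), and let \(X\) and \(Y\) be as in the proof of Lemma~\ref{lem:reverse}, with any \(R<1\).

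The field \(v=\chi_EY\) is of the form \(f(|x|)x\), so \(\hat v(\xi)\) is parallel to \(\xi\). For \(A=N\Gamma-(\tr\Gamma)I\), we have
\[
 \tilde A(\xi)\xi=\bigl(N(1-s)-(d-s)\bigr)m(\xi)\xi=0 .
\]
So the Fourier term in \eqref{eq:plancherel} vanishes. With \eqref{eq:Phi2} and \eqref{eq:var1}, this gives \(|R\Phi'-N\Phi|\le CR^{d-s}\). Integrating,
\begin{equation}\label{eq:equality}
 |R^{-N}\Phi(R)-r^{-N}\Phi(r)|\le C_3r^{d-s-N}\qquad\text{for }0<r\le R<1 .
\end{equation}

Let \(\Phi_n\) correspond to the set \(E_n\) of Lemma~\ref{lem:radial}. Then \(\Phi_n(\frac12)\to\infty\). For fixed \(n\) we have \(r^{s-d}\Phi_n(r)\to0\) as \(r\to0\), because \(0\notin\partial E_n\). Hence, for large \(n\), there is \(\rho_n<\frac12\) with \(\Phi_n(\rho_n)=2C_3\rho_n^{d-s}\). By \eqref{eq:equality}, \(\rho_n\to0\), and the function \(\Phi\) associated with \(F_n=E_n/\rho_n\) satisfies
\[
 C_3R^N\le\Phi(R)\le3C_3R^N\qquad\text{for }1\le R<1/\rho_n .
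\]
By \eqref{eq:mu-per}, \(\Per_s(F_n;B_R)\) is comparable to \(R^N\) for \(1\le R<1/(2\rho_n)\).

A subsequence of \(F_n\) therefore converges in \(L^1_{\rm loc}(\R^d)\) to a radial set \(F\). By Theorem~\ref{thm:compact}, the set \(F\) is stationary in \(\R^d\), and \(\Per_s(F;B_R)\) is comparable to \(R^N\) for all \(R\ge1\).

It remains to describe \(\partial F\). A radial cone is either empty or the whole space, so Theorems~\ref{thm:known} and~\ref{thm:volume} imply \(0\notin\partial F\). By Theorem~\ref{thm:known}, the radial set \(\partial F\) has locally finite \(\mathcal H^{d-1}\) measure. Hence it is a locally finite union of spheres, and stationarity gives \(\curv_{s,F}=0\).
\end{proof}

\section{Proof of Theorem \texorpdfstring{\ref{thm:manifold}}{1.7}}\label{sec:manifold}

We keep \(K(y)=|y|^{-d-s}\) and \(N\) as in \eqref{eq:N}. Constants may now depend on \((M,g)\). The only new ingredient is that, in a small chart, a stationary set satisfies \eqref{eq:almost}.

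\begin{lemma}\label{lem:chart}
There are \(\rho_0,C>0\) with the following property. Let \(E\subset M\) be stationary, \(q\in M\), and \(0<\rho\le\rho_0\). Then
\[
 \tilde E=\{x\in B_2:\exp_q(\rho x)\in E\}\subset\R^d
\]
is \((C\rho,C)\)-stationary. If \(\mu\) is the measure associated with \(\tilde E\), then \(\mu(A)+|A|\) is comparable to \(\rho^{s-d}\mu_E(\exp_q(\rho A))+|A|\), uniformly over Borel sets \(A\subset B_1\).
\end{lemma}

\begin{proof}
Write \(\ell=\dist(x,y)\). Near the diagonal, the heat kernel has the small-time expansion
\[
 H_t\sim(4\pi t)^{-d/2}\exp(-\ell^2/4t)\sum_ju_jt^j,
\]
with smooth \(u_j\) and \(u_0=1+O(\ell^2)\), and this expansion can be differentiated \cite[Theorem 2.30]{BGV}. Integrating in \(t\), we find that near the diagonal
\[
 K_s=\ell^{-d-s}+Z,\qquad|Z|+\ell|\nabla Z|\le C\ell^{2-d-s}.
\]
Away from the diagonal \(K_s\) is smooth, so \(K_s+\ell|\nabla K_s|\le C\ell^{-d-s}\) everywhere.

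In normal coordinates at \(q\) we can write \(\ell^2=(x-y)\cdot G(x,y)(x-y)\), with \(G\) smooth and \(G(0,0)=I\), uniformly in \(q\). Let \(\mathcal K(x,y)\) be the kernel \(K_s\) in the rescaled coordinates, multiplied by \(\rho^{d+s}\) and by the Riemannian volume densities at \(\rho x\) and \(\rho y\). With \(K=K(x-y)\), the above gives, on \(B_2\times B_2\),
\begin{equation}\label{eq:kernel}
 |\mathcal K-K|+|x-y||\nabla_y(\mathcal K-K)|\le C\rho\,(|x|+|x-y|)K,\qquad|(\nabla_x+\nabla_y)\mathcal K|\le C\rho K .
\end{equation}
The interaction of \(A\subset B_1\) with the exterior of the chart is at most \(C|A|\) after rescaling. So the statement about the measures follows when \(\rho_0\) is small.

Let \(X\in C^2_c(B_{1/2};\R^d)\), and consider the rescaled first variation of \(\Per_s(E)\) along \(X\), which is zero. The pairs with one point outside the chart contribute \(O(\|X\|_{W^{1,1}})\). The other pairs contribute the integral over \(\tilde E\times(B_2\setminus\tilde E)\) of
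\[
 \bigl(\dv X(x)+\dv X(y)\bigr)\mathcal K-\nabla_y\mathcal K\cdot\bigl(X(x)-X(y)\bigr)+X(x)\cdot(\nabla_x+\nabla_y)\mathcal K .
\]

As in Lemma~\ref{lem:variation}, replacing \(\dv X(y)\) by \(\dv X(x)\) and \(X(x)-X(y)\) by \(DX(x)(x-y)\) changes this integral by at most \(C[DX]_s\). By \eqref{eq:kernel}, the new integrand differs from \(\Gamma(x-y):DX(x)\) by at most
\[
 C\rho\,\bigl(|x||DX(x)|+|X(x)|\bigr)K+C|DX(x)|\,|x-y|K .
\]
The first term gives the first term on the right of \eqref{eq:almost}. The second has integral at most \(C\|DX\|_{L^1}\), and so does the part of \(\int S:DX\) that comes from \(y\notin B_2\). Since \(\|X\|_{W^{1,1}}\le C[DX]_s\) for \(X\) supported in \(B_{1/2}\), we obtain \eqref{eq:almost}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manifold}]
Decrease \(\rho_0\) so that \(C\rho_0\le\kappa_0\). From now on balls are geodesic balls. By Lemmas~\ref{lem:chart} and~\ref{lem:reverse}(i), the measure \(\mu_E\) satisfies \eqref{eq:doubling} at every point of \(M\), for \(R\le\rho_0/4\). Since \(M\) is compact and connected, a chain of balls gives
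\begin{equation}\label{eq:global}
 P\le Cr^{-N}\bigl(\mu_E(B_r(q))+r^{d-s}\bigr)\qquad\text{for all }q\in M,\ 0<r\le\rho_0/4 .
\end{equation}
If \(B_r(q)\) misses \(\partial E\), then \(\mu_E(B_r(q))\le Cr^{d-s}\), and so \(P\le Cr^{-s(d-s)/(1-s)}\). As \(M\) has finite diameter, this proves the first estimate in \eqref{eq:manifold}.

By Lemmas~\ref{lem:chart} and~\ref{lem:Lp}(i), the proof of \eqref{eq:RH} applies to the weight
\[
 w(z)=\delta^{-d}\mu_E(B_\delta(z))+\delta^{-s}.
\]
So \eqref{eq:RH} holds for all \(x\in M\), and for all \(R\) and \(\delta\) below a constant that depends only on \((M,g)\) and \(s\). The second estimate in \eqref{eq:manifold} now follows as in the last two paragraphs of the proof of Theorem~\ref{thm:harnack}, with \eqref{eq:global} providing the lower bound for \(\int_Bw\).

Finally, suppose that \(P_k=\Per_s(E_k)\to\infty\) and \(\mu_{E_k}/P_k\rightharpoonup\mu_\infty\). Fix a small \(\delta\). The corresponding weights satisfy
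\[
 w_k/P_k\to h_\delta:=\delta^{-d}\mu_\infty(B_\delta(\cdot))
\]
boundedly and almost everywhere. Hence \(h_\delta\) satisfies \eqref{eq:RH}, with a constant independent of \(\delta\). In particular, \(h_\delta\) is bounded in \(L^p(M)\).

As \(\delta\to0\), the measures \(h_\delta\,d\!\vol\) converge weakly to a dimensional multiple of \(\mu_\infty\). So \(\mu_\infty\) has a density \(h\in L^p(M)\), and \(h\) also satisfies \eqref{eq:RH}. Since \(\int_Mh=1\) and \(M\) is connected, \(h\) has positive integral on every ball. Being locally an \(A_\infty\) weight, it is positive almost everywhere.
\end{proof}

\end{document}
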